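\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\msg}[1]{\mathsf{#1}}

\title{Breaking the $O(nm)$ Barrier for Leader Election\\ in Directed Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Electing a leader in an asynchronous network with $n$ nodes and $m$ two-way
links takes $O(m+n\log n)$ messages. When the links are one-way and the network
is only known to be strongly connected, the best worst-case bound has been
$O(nm)$ messages of logarithmic size, due to Gafni and Afek in 1984. \emph{Must
one-way links cost a factor of $n$?} This paper shows that they need not, at any
density.

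The main result is a Monte Carlo algorithm that elects a leader and terminates
after sending $m\,n^{1/3+o(1)}$ bits, with high probability, on every strongly
connected network. A second algorithm is deterministic and sends $\Ot(n^2)$
bits, which is optimal up to logarithmic factors on dense networks. It also
builds a spanning in-tree and out-tree. Building either tree is shown to require
$\Omega(n^2)$ bits at every density, even with randomization. The bit complexity
of spanning trees in directed networks is therefore $\tilde\Theta(n^2)$, and on
sparse networks election is polynomially cheaper.

The main technical ingredient is a decomposition of the network into an acyclic
arrangement of low-diameter groups and a set of cut arcs with few heads. The
nodes can compute it cheaply although they can search only along the direction
of the links.
\end{abstract}

\section{Introduction}

A message sent over a one-way link cannot be acknowledged over that link. This
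paper asks how much communication it takes to compensate.

A \defn{directed} (or \defn{unidirectional}) \defn{network} is a strongly
connected digraph with $n$ nodes and $m$ arcs in which messages travel only
along the arcs, with arbitrary finite delays. Nodes have distinct identifiers
and know neither the topology nor $n$. In \defn{leader election}, all nodes must
output the identifier of the same node and halt. The cost of an algorithm is the
total number of messages, each of $O(\log n)$ bits. The notation $\Ot$ hides
factors polylogarithmic in $n$, and \defn{with high probability} means with
probability at least $1-n^{-\gamma}$ for any desired constant $\gamma$.

The requirement to halt is essential. Spreading the smallest identifier is easy.
The difficulty is for some node to become sure that no smaller one is still on
its way. The same difficulty appears in computing the AND of input bits and in
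confirming that a broadcast has reached everyone.

\paragraph{Problem and history.}
With two-way links, the algorithm of Gallager, Humblet and Spira~\cite{GHS}
elects a leader with $O(m+n\log n)$ messages. Even Monte Carlo algorithms need
$\Omega(m)$ messages~\cite{KPPRT}. That lower bound also applies to directed
networks, since a two-way link is a pair of arcs. On rings, one-way links cause
no asymptotic loss: $O(n\log n)$ messages suffice~\cite{DKR,Peterson}.

For general directed networks, Gafni and Afek~\cite{GA,AG} gave a deterministic
algorithm with $O(nm)$ messages and $O(nm+n^2\log n)$ bits. It also constructs
two spanning trees, one directed into the leader and one out of it. Kuhn and
Oshman~\cite{KO} later studied time complexity in synchronous directed networks.
Their randomized algorithm computes a minimum in $\Ot(D+\sqrt n)$ rounds, where
$D$ is the unknown diameter. Simulating each round with a message on every arc
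gives $\Ot(m(D+\sqrt n))$ messages, which is again $\Ot(nm)$ when the diameter
is large. To my knowledge, no algorithm with $o(nm)$ messages on all networks
was known. Table~\ref{tab} compares the bounds.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|c|}\hline
 & Messages & $m=\Theta(n)$ & $m=\Theta(n^2)$ & Deterministic?\\ \hline\hline
Gafni and Afek~\cite{GA,AG} & $O(nm)$ & $n^2$ & $n^3$ & Yes\\ \hline
Kuhn and Oshman~\cite{KO}, simulated & $\Ot(m(D+\sqrt n))$ & $n^2$ & $n^3$ & No\\ \hline
Theorem~\ref{thm:rand} & $m\,n^{1/3+o(1)}$ & $n^{4/3}$ & $n^{7/3}$ & No\\ \hline
Theorem~\ref{thm:det} & $O(n^2\log^2 n)$ & $n^2$ & $n^2$ & Yes\\ \hline\hline
Lower bound~\cite{KPPRT} & $\Omega(m)$ & $n$ & $n^2$ & \\ \hline
\end{tabular}
\caption{Leader election in asynchronous directed networks. The third and fourth
columns give the worst case over $D$ and omit $n^{o(1)}$ factors.}
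\label{tab}
\end{table}

\subsection{Contributions}

\begin{itemize}
\item (Sections~\ref{sec:decomp}--\ref{sec:elect}.) A Monte Carlo election
algorithm with $m\,n^{1/3}2^{O(\sqrt{\log n})}$ messages. It also computes
minima and confirms broadcasts. A variant that never errs uses
$m\,n^{1/2+o(1)}$ messages.
\item (Section~\ref{sec:det}.) A deterministic algorithm that elects a leader
and builds both spanning trees with $O(n^2\log^2 n)$ messages.
\item (Section~\ref{sec:lower}.) A lower bound of $\Omega(n^2)$ bits for
building either tree, at every density.
\end{itemize}

Up to logarithmic factors, these results determine the cost of spanning trees at
all densities and the cost of election on dense networks. They do not determine
the cost of election on sparse networks, where the gap shrinks from a factor of
$n$ to a factor of $n^{1/3+o(1)}$. Only communication is optimized here. In
particular, both algorithms use more local memory than the $O(\log n)$ bits per
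link of~\cite{AG}.

\subsection{Overview of the Algorithms}

By the lower bound, a subquadratic election algorithm cannot build a spanning
tree. The randomized algorithm instead arranges for a chain of messages to lead
from every node to the deciding node, without most nodes ever learning which of
their outgoing links lie on these chains.

One round, in which every node waits for all its in-neighbors, costs $m$
messages and extends such chains by one arc. If the network were acyclic, one
pass in topological order would extend them along whole paths at the same cost.
The algorithm obtains something in between. For a parameter $R$, it spends about
$Rm$ messages to partition the nodes into groups that can synchronize
internally. The arcs between groups are acyclic, except for \emph{cut} arcs,
which have about $n/R$ distinct heads. A \emph{sweep} then costs about $m$
messages and extends every chain to its next cut arc. So $R$ sweeps pass about
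$R$ cut arcs.

Next, about $n/R^2$ heads of cut arcs are sampled as \emph{landmarks}. Each
landmark floods one announcement before its sweeps and one after. A node decides
when it has finished its own sweeps and every landmark it has heard of has
finished too. The total cost is about $m(R+n/R^2)$, which is $mn^{1/3}$ for the
best $R$.

\paragraph{Searching in one direction.}
Directed low-diameter decompositions, such as the one of Bernstein, Nanongkai
and Wulff-Nilsen~\cite{BNW}, carve out both forward and backward balls. Backward
balls are the obstacle here. A node that can reach $c$ in a few steps may be
very far from $c$, so it is expensive to tell it that it belongs to the ball.
The decomposition below searches backward from $c$ only \emph{inside} a forward
ball of $c$, where $c$ can run the search by remote control. The analysis shows
that this limited information is enough.

\paragraph{Earlier ideas used.}
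The counting step in Lemma~\ref{lem:shrink} is the asymmetry argument that
Fineman~\cite{Fineman} used for random pivots, together with searches of random,
decreasing radius. Sampling many pivots at increasing rates and splitting
vertices by their relation to all of them is due to Jambulapati, Liu and
Sidford~\cite{JLS}. Related filtering arguments appear in work on roundtrip
covers~\cite{CLRS}. Sweeps combine Awerbuch's $\alpha$ and $\beta$
synchronizers~\cite{Awerbuch}. Hitting long paths with random vertices is the
technique of Ullman and Yannakakis~\cite{UY}, and the closest earlier randomized
stopping rule for directed networks is that of Kuhn and Oshman~\cite{KO}. The
deterministic algorithm uses path-based search for strong
components~\cite{Gabow}, finds a leaving arc by aggregation and binary search in
the manner of King, Kutten and Thorup~\cite{KKT}, and eliminates competing
explorers in levels as in~\cite{Peterson,DKR,KKM}.

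\section{Preliminaries}\label{sec:prelim}

\paragraph{Model.}
The network $G=(V,E)$ is a simple strongly connected digraph with $n\ge2$, so
$n\le m<n^2$. An arc $(u,v)$ has \defn{tail} $u$ and \defn{head} $v$. It is a
reliable first-in first-out (FIFO) channel from $u$ to $v$. Identifiers are
distinct $w$-bit strings, where $\log n\le w=O(\log n)$ and logarithms are
binary. A node initially knows $w$, its identifier, and its own in-ports and
out-ports, which are numbered arbitrarily. It does not know where they lead.

A nonempty set of nodes wakes up spontaneously, and any other node wakes up on
its first message. Nodes have no clocks and act only on waking or on receiving a
message. They have private random bits. Wake-up times and delays are chosen by
an adversary who may see all the random bits. A message is a nonempty string of
$O(w)$ bits. Longer data is sent as several messages followed by an end marker.

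Messages carry tags naming the part of the algorithm they belong to. Unless
stated otherwise, a message that arrives before its recipient has reached that
part is stored, and stored messages are handled in order of arrival. To
\defn{flood} an item means that every node forwards it on all its out-arcs when
it first obtains it. To flood it \defn{within} a set means that only the nodes
of the set do so.

\paragraph{Causality.}
An event $e$ \defn{precedes} an event $e'$ if they are joined by a sequence of
steps, each going from an event to a later event at the same node, or from the
sending of a message to its arrival~\cite{Lamport}.

\paragraph{Tools.}
If $X$ is a sum of independent indicator variables with $\mathbb E X\le\mu$, then
$\Pr[X\ge6\mu]\le2^{-6\mu}$ by a standard Chernoff bound. Throughout, $a$ is a
sufficiently large integer constant, and
\[
L=\lceil\sqrt w\,\rceil,\qquad K=2^L,\qquad \lambda=6aKw .
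\]
All nodes know these values. Note that $K^L\ge n$, and that $L$, $\lambda$ and
$5^L$ are all $2^{O(\sqrt{\log n})}$.

\section{A Decomposition into Ordered Groups}\label{sec:decomp}

This section defines the decomposition as a random object and ignores
communication. It has an integer parameter $R\ge1$. It partitions $V$ into
\defn{groups} and classifies each arc as \defn{internal}, \defn{ascending} or
\defn{cut}. It works in $L$ levels, each of which places balls around random
pivots. A run is \defn{light} if, at each level, every vertex lies in at most
$\lambda$ balls. A \defn{breakpoint} is the head of a cut arc.

\begin{lemma}\label{lem:decomp}
The decomposition has the following properties.
\begin{enumerate}
\item Both ends of an internal arc lie in one group. The groups can be ordered
so that every ascending arc goes from a group to a strictly later group.
\item The run is light with probability at least $1-2Ln^2e^{-aw/2}$.
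\item The set $S$ of breakpoints satisfies
$\mathbb E\bigl[\,|S|\cdot\mathbf 1_{\mathrm{light}}\bigr]\le2\lambda Ln/R$.
\end{enumerate}
\end{lemma}

\subsection{The Construction}

Let $G_0=G$, $N_t=K^{L-t}$ and $s_t=5^{L-1-t}R$. Level $t$, for
$t=0,\dots,L-1$, acts on a subgraph $G_t$. Within a level, write $s=s_t$ and let
$d$ be directed distance in $G_t$, possibly infinite.

\begin{enumerate}
\item Each vertex of $G_t$ independently becomes a \defn{pivot} with probability
$p_t=\min\{1,aw/N_{t+1}\}$. The \defn{ball} of a pivot $c$ is
$B_c=\{u: d(c,u)\le5s\}$.

\item Each pivot $c$ draws $\alpha_c\in\{s,\dots,2s-1\}$ and
$\beta_c\in\{2s,\dots,3s-1\}$ uniformly and independently. For each vertex $u$
of $G_t$, define
\[
\sigma_c(u)=\begin{cases}
0&\text{if } d(c,u)>\alpha_c,\\
1&\text{if } d(c,u)\le\alpha_c\text{ and }d(u,c)\le\beta_c,\\
2&\text{if } d(c,u)\le\alpha_c\text{ and }d(u,c)>\beta_c.
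\end{cases}
\]
The \defn{signature} of $u$ is the vector $(\sigma_c(u))_c$. Its \defn{height}
is $h_t(u)=\sum_c\sigma_c(u)$.

\item A vertex $u$ is \defn{captured} if $\sigma_c(u)=1$ for some $c$. The least
such pivot is its \defn{owner}. The captured vertices with owner $c$ and height
$j$ form the group $(t,c,j)$.

\item An arc $(u,v)$ of $G_t$ is cut if $\sigma_c(u)>\sigma_c(v)$ for some $c$.
Otherwise it is ascending if $h_t(u)<h_t(v)$. In the remaining case, $u$ and $v$
have the same signature. Then either they are captured into the same group and
the arc is internal, or neither is captured and the arc is left unclassified.

\item $G_{t+1}$ consists of the uncaptured vertices and the unclassified arcs.
\end{enumerate}

Every pivot is captured, since $\sigma_c(c)=1$. As $p_{L-1}=1$, the graph $G_L$
is empty. Thus every vertex gets a group and every arc gets a class.

\subsection{Backward Balls Shrink}

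The sampling rate grows by a factor of $K$ per level. To keep the run light, the
number of vertices that can reach a given vertex quickly must fall at the same
rate.

\begin{lemma}\label{lem:shrink}
Fix $G_t$. With probability at least $1-n^2e^{-aw/2}$, every vertex $v$ of
$G_{t+1}$ can be reached within $s_t$ steps in $G_{t+1}$ from at most $N_{t+1}$
vertices.
\end{lemma}

\begin{proof}
Fix a vertex $v$ of $G_t$ and let $A=\{u:d(u,v)\le s\}$. For $c,u\in A$, say
that $c$ \defn{spares} $u$ if
\[
d(c,u)<2s<d(u,c).
\]
No vertex spares itself, and no two vertices spare each other.

Suppose that $v$ is in $G_{t+1}$ and that $u$ reaches $v$ within $s$ steps
there. Then $u\in A$, and $u$ has the same signature as $v$. Let $c\in A$ be a
pivot. We have $d(c,v)\le s\le\alpha_c$ and $v$ is not captured, so
$\sigma_c(v)=2$. Hence $\sigma_c(u)=2$, which gives $d(c,u)\le\alpha_c<2s$ and
$d(u,c)>\beta_c\ge2s$. So \emph{every pivot in $A$ spares $u$}.

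Let $\tau=N_{t+1}/2$. Let $U$ be the set of those $u\in A$ that fewer than
$\tau$ vertices of $A$ fail to spare. This set depends only on $G_t$ and $v$.
Count the pairs $(c,u)\in U\times U$ in which $c$ does not spare $u$. There are
at most $\tau|U|$ by the definition of $U$, and at least $|U|(|U|+1)/2$ by
asymmetry. Therefore $|U|\le2\tau=N_{t+1}$.

For $u\in A\setminus U$, the probability that every pivot in $A$ spares $u$ is
at most $(1-p_t)^{\tau}\le e^{-aw/2}$. A union bound over the pairs $(u,v)$
completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:decomp}}

\emph{Part 1.} The claim about internal arcs holds by construction. Give a
vertex $u$ captured at level $t$ the key $(h_0(u),\dots,h_t(u))$, padded with
zeros to length $L$. The two ends of any arc of $G_t$ agree on
$h_0,\dots,h_{t-1}$. All members of the group $(t,c,j)$ are reachable from $c$
in $G_t$ and have $h_t=j$, so they have the same key. Along an arc declared
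ascending at level $t$, the first $t$ entries of the key stay equal and the next
one increases. Ordering the groups lexicographically by key, with ties broken
arbitrarily, proves the claim.

\emph{Part 2.} Consider the statement that every vertex of $G_t$ can be reached
within $5s_t$ steps in $G_t$ from at most $N_t$ vertices. It is true for $t=0$
because $N_0\ge n$. Since $5s_{t+1}=s_t$, Lemma~\ref{lem:shrink} shows that it
fails at any given later level with probability at most $n^2e^{-aw/2}$. Fix a
$G_t$ for which it is true. The number of balls containing a given vertex is a
sum of independent indicators with mean at most $N_tp_t\le aKw$. So some vertex
lies in more than $\lambda$ balls with probability at most
$n2^{-\lambda}\le n^2e^{-aw/2}$. Now sum over the $L$ levels.

\emph{Part 3.} Suppose that $(u,v)$ is an arc of $G_t$ with
$\sigma_c(u)>\sigma_c(v)$. If $\sigma_c(v)=0$, then
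\[
d(c,u)\le\alpha_c<d(c,v)\le d(c,u)+1,
\]
so $\alpha_c=d(c,v)-1$. Otherwise $\sigma_c(v)=1$ and $\sigma_c(u)=2$, and then
\[
d(v,c)\le\beta_c<d(u,c)\le d(v,c)+1,
\]
so $\beta_c=d(v,c)$. In both cases $v\in B_c$.

Condition on $G_t$ and on its pivots. This fixes the balls and leaves
$\alpha_c$ and $\beta_c$ uniform. If $v$ lies in at most $\lambda$ balls, it
becomes a breakpoint at this level with probability at most
$2\lambda/s_t\le2\lambda/R$. If it lies in more, the run is not light. Summing
over vertices and levels gives the bound. \qed

\section{Building the Decomposition over One-Way Links}\label{sec:build}

For a pivot $c$ of level $t$, let $I_c$ denote a breadth-first in-tree of the
induced subgraph $G_t[B_c]$, rooted at $c$ and truncated at depth $\beta_c$. For
a vertex $u$ with $d(c,u)\le\alpha_c$,
\begin{equation}\label{eq:local}
\sigma_c(u)=1\quad\text{if and only if}\quad u\in I_c .
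\end{equation}
Indeed, a path of length at most $\beta_c$ from $u$ to $c$ stays within distance
$\alpha_c+\beta_c<5s$ from $c$, and so it lies in $B_c$. In particular, $I_c$
contains all the groups that $c$ owns.

\begin{lemma}\label{lem:build}
For $R\le2^{O(w)}$, there is an asynchronous protocol that every node finishes,
knowing the following: its group; the classes of its in-arcs; the balls $B_c$
and trees $I_c$ that contain it; and its parent out-port and child in-ports in
each such tree. The result depends on the network and the random bits, and not
on the delays. A light run sends $O(\lambda5^LRm)$ messages.
\end{lemma}

\begin{proof}
At the start of level $t$, each vertex of $G_t$ knows which of its
\emph{in-arcs} belong to $G_t$. It need not know this about its out-arcs.
Whenever it has to address all its out-neighbors, it therefore sends on all its
out-arcs in $G$. A head discards the level-$t$ messages that arrive on arcs
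outside $G_t$. A level has three steps.

\paragraph{Step 1: forward search.}
A \defn{route} is a path written as a list of (identifier, out-port) pairs. The
step has rounds $0,\dots,5s$. In round $i$, a vertex $u$ sends on each out-arc a
record for every pivot $c$ with $d(c,u)=i$, followed by an end marker. The
record holds $c$, $\alpha_c$, and $u$'s route from $c$ extended by this arc. A
pivot's own route is empty. A vertex finishes the round when it has received the
marker on all its in-arcs in $G_t$. If it first hears of $c$ in a round $i<5s$,
then its distance from $c$ is $i+1$, and it adopts the route received on the
lowest-numbered port in that round.

The adopted routes form an out-tree $T_c$ that spans $B_c$ and has depth at most
$5s$. For every arc $(u,v)$ of $G_t[B_c]$, the head $v$ now knows $u$'s route
and the out-port of $(u,v)$ at $u$. A record takes $O(s)$ messages, so in a
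light run the step costs $O(\lambda sm)$.

\paragraph{Step 2: backward search by remote control.}
Each pivot $c$ builds $I_c$ sequentially. The vertices of $B_c$ serve all their
pivots concurrently, with separate tables for each.

The pivot keeps a set $Q$ of \defn{addressable} vertices, initially $\{c\}$. The
set is closed under taking parents in $T_c$. For every $x\in Q$, each proper
ancestor of $x$ in $T_c$ stores the out-port that leads toward $x$. So $c$ can
deliver a message to $x$ at cost at most $5s$.

Suppose that $c$ knows a vertex $x\notin Q$, its parent $y\in Q$, and the port
of $(y,x)$. It then makes $x$ addressable by sending these three values to $y$.
Each vertex on the way stores for $x$ the port it uses for $y$, and $y$ stores
the given port. Later messages to $x$ follow the same FIFO channels, so they
find these entries in place.

Initially $I_c=\{c\}$. Every member of $I_c$ will be addressable, and every
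member other than $c$ will know the out-port to its parent in $I_c$. Hence $c$
can put a question to a member along $T_c$ and receive a one-message answer
along $I_c$, at cost $O(s)$.

The pivot processes the members $v$ of depth less than $\beta_c$ in
breadth-first order. It asks $v$ for its in-arcs $(u,v)$ in $G_t[B_c]$, one at a
time in port order. Whenever $u\notin I_c$, it does the following.
\begin{enumerate}
\item It asks $v$ for the entries of $u$'s route, one at a time from the end,
until it meets a vertex of $Q$. Nothing is asked if $u\in Q$.
\item It makes the new vertices on this route addressable, from the top down,
ending with $u$.
\item It tells $u$ to join $I_c$ with the port of $(u,v)$ as its parent port,
and waits for $u$ to acknowledge along $I_c$.
\end{enumerate}
When the search is complete, $c$ floods a message $\msg{done}(c)$ within $B_c$.

There are $O(1)$ operations for each member of $I_c$, each arc of $G_t[B_c]$,
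and each vertex added to $Q$. Each operation costs $O(s)$. In a light run every
vertex and arc lies in at most $\lambda$ balls. The step, floods included,
therefore costs $O(\lambda sm)$.

\paragraph{Step 3: classification.}
A vertex $u$ waits for $\msg{done}(c)$ from every $c$ with $u\in B_c$. By
\eqref{eq:local}, it then knows its signature. On each out-arc it sends the
nonzero entries of the signature and the list of trees $I_c$ in which this arc
is its parent arc. It waits for the same data on its in-arcs in $G_t$. It can
now classify those arcs and identify its children. If it is captured, it has
finished; otherwise it starts level $t+1$. The step costs $O(\lambda m)$.

\medskip
There is no deadlock. A node's first action is to send on all its out-arcs, so
all nodes wake up. If all vertices of $G_t$ start level $t$, they all finish
Step~1, by induction on the round. The search of $c$ needs only vertices of
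$B_c$, and they serve it until it ends. So all vertices of $G_t$ finish
Steps~2 and~3. None of the choices that define routes, trees or signatures
depends on arrival times. Finally, $\sum_ts_t\le5^LR$ gives the total cost.
\end{proof}

\section{Randomized Election}\label{sec:elect}

This section proves the main theorem.

\begin{theorem}\label{thm:rand}
There is a randomized algorithm with the following guarantee on every directed
network. With high probability, for all wake-up times and delays, every node
outputs the least identifier and halts, and at most
$m\,n^{1/3}2^{O(\sqrt{\log n})}$ messages of $O(\log n)$ bits are sent.
\end{theorem}

The algorithm makes a sequence of \defn{attempts}, each with its own value of
$R$ and fresh random bits. An attempt builds the decomposition and then runs
$R+1$ sweeps. Sections~\ref{sec:sweep} and~\ref{sec:land} describe one attempt,
and ``precedes'' there refers only to the events and messages of that attempt.
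Section~\ref{sec:attempts} puts the attempts together.

\subsection{Sweeps}\label{sec:sweep}

On finishing the protocol of Lemma~\ref{lem:build}, a node sends \defn{pulse
$0$} on all its out-arcs. For $1\le i\le R+1$, a node is \defn{$i$-ready} once
\begin{itemize}
\item it has sent pulse $i-1$,
\item it has received pulse $i$ on every ascending in-arc, and
\item it has received pulse $i-1$ on every cut in-arc.
\end{itemize}

In a light run all heights are at most $2\lambda$. For each pivot $c$ of each
level $t$, and each $j\in\{1,\dots,2\lambda\}$, the group $X=(t,c,j)$ is served
as follows, even if it is empty. A vertex of $I_c$ sends $\msg{report}(X,i)$ to
its parent once it has received this report from all its children and, if it
belongs to $X$, is $i$-ready. When the same condition holds at the root $c$, the
root floods $\msg{go}(X,i)$ within $B_c$. A member of $X$ that obtains
$\msg{go}(X,i)$ sends pulse $i$ on all its out-arcs.

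\begin{lemma}\label{lem:live}
In a light run in which all nodes keep participating, every node eventually
sends pulse $R+1$. The sweeps send $O(\lambda^2LRm)$ messages.
\end{lemma}

\begin{proof}
Use induction on $i$, and for fixed $i$ on the order of the groups from
Lemma~\ref{lem:decomp}. Suppose that all nodes send pulse $i-1$, and that all
members of groups before $X$ send pulse $i$. Then every member of $X$ becomes
$i$-ready. Vertices of $I_c$ outside $X$ wait only for their children. So the
reports reach $c$, and every member of $X$ sends pulse $i$.

A vertex lies in at most $\lambda L$ balls, each serving $2\lambda$ groups. Thus
an arc carries $O(\lambda^2L)$ messages per sweep.
\end{proof}

\begin{lemma}\label{lem:reach}
Suppose that some path from $u$ to $v$ has at most $R$ cut arcs. If $v$ sends
pulse $R+1$, then $u$'s sending of pulse $0$ precedes this event.
\end{lemma}

\begin{proof}
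Let $g(x,i)$ be the event in which the owner of $x$'s group issues the $i$th
$\msg{go}$ for that group. It cannot occur unless $x$ has become $i$-ready and
reports have carried this fact to the owner. So it is preceded by $x$'s pulse
$i-1$. In turn, $x$'s pulse $i$ is preceded by $g(x,i)$. For an arc $(x,y)$ we
obtain:
\begin{itemize}
\item if the arc is internal, $g(y,i)$ is the same event as $g(x,i)$;
\item if it is ascending, $g(y,i)$ is preceded by $g(x,i)$;
\item if it is cut, $g(y,i+1)$ is preceded by $g(x,i)$.
\end{itemize}
Let the path have $k\le R$ cut arcs. If $v$ sends pulse $R+1$, then $g(v,k+1)$
precedes this event. Following the path backward from $g(v,k+1)$ leads to
$g(u,1)$, and hence to $u$'s pulse $0$.
\end{proof}

\subsection{Landmarks and the Decision Rule}\label{sec:land}

A node knows whether it is a breakpoint. Each breakpoint independently becomes a
\defn{landmark} with probability $q=\min\{1,aw/R\}$. A landmark $x$ floods the
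\defn{announcement} $\msg{open}(x)$ just before it sends pulse $0$. It floods
$\msg{close}(x)$ just after it sends pulse $R+1$. Announcements are never stored
for later: a node records and forwards a new one as soon as it arrives. In
addition, every node keeps a value $\mu$, initially its own identifier. Every
message carries the sender's current $\mu$, and on arrival the recipient lowers
its own $\mu$ to that value if it is smaller.

Since channels are FIFO, every message on an arc travels behind all the
announcements that its sender knew. Induction along a chain of messages gives
the following fact.
\begin{quote}
$(\ast)$\quad If an event at $x$ precedes an event at $y$, then at the second
event $y$ knows every announcement that $x$ knew at the first, and $y$'s value
$\mu$ is at most the identifier of $x$.
\end{quote}

A node \defn{decides} as soon as it has sent pulse $R+1$ and knows
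$\msg{close}(x)$ for every $x$ for which it knows $\msg{open}(x)$.

For the analysis, fix in advance a simple path $P_{uv}$ from $u$ to $v$ for each
ordered pair of nodes. Call the attempt \defn{well marked} if, on each $P_{uv}$,
among any $R$ successive cut arcs at least one has a landmark as its head. The
arcs of a simple path have distinct heads. Conditioned on the decomposition, the
attempt therefore fails to be well marked with probability at most
\begin{equation}\label{eq:mark}
n^3(1-q)^R\le n^3e^{-aw}.
\end{equation}

\begin{lemma}\label{lem:safe}
If a node $v$ decides in a well-marked attempt, then every node's pulse $0$
precedes the decision. In particular, $v$'s value $\mu$ is then the least
identifier in the network.
\end{lemma}

\begin{proof}
Fix a node $u$. Let $x_1,\dots,x_r$ be the landmarks among the interior vertices
of $P_{uv}$, in order. Put $x_0=u$ and $x_{r+1}=v$. On the segment from $x_i$ to
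$x_{i+1}$, only the last arc can have a landmark as its head. So the segment has
at most $R$ cut arcs.

We show by downward induction on $i\le r$ that $x_i$'s pulse $0$ precedes the
decision. For $i=r$ this follows from Lemma~\ref{lem:reach}, because $v$ has
sent pulse $R+1$. Suppose it holds for some $i\ge1$. By $(\ast)$, $v$ knows
$\msg{open}(x_i)$ when it decides. By the decision rule, it also knows
$\msg{close}(x_i)$. Hence $x_i$'s pulse $R+1$ precedes the decision.
Lemma~\ref{lem:reach}, applied to the segment from $x_{i-1}$ to $x_i$, gives the
claim for $i-1$.

The case $i=0$ is the first assertion. The second follows from $(\ast)$.
\end{proof}

\subsection{The Full Algorithm and Proof of Theorem~\ref{thm:rand}}
\label{sec:attempts}

The best value of $R$ depends on $n$, which is unknown. Attempt number
$j=1,2,\dots$ uses
\[
R_j=2^{\lceil j/(aw)\rceil},
\]
so each power of two is tried $aw$ times. Messages carry their attempt number,
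and every node begins in attempt $1$. The following rules connect the attempts.
\begin{itemize}
\item A node that learns more than $R_j$ distinct $\msg{open}$ announcements in
attempt $j$ \defn{overflows}. It leaves that attempt at once and starts attempt
$j+1$.
\item A node that receives a message of a later attempt leaves its own, starts
the later one, and then handles the message. Messages of earlier attempts are
discarded.
\item A node that decides floods $\msg{result}(\mu)$, a message that belongs to
no attempt. Every node forwards the first result it obtains, outputs it, and
halts.
\end{itemize}

Think of the random bits of all attempts as drawn in advance. They determine the
decomposition and the landmarks of each attempt, whether or not it is completed.
An attempt that some nodes leave behaves like one in which the messages to those
nodes are delayed indefinitely. So it computes part of the same objects and
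obeys the same message bounds, and Lemmas~\ref{lem:reach} and~\ref{lem:safe}
apply to it.

\paragraph{The good event.}
Let $R^*$ be the least power of two with $(R^*)^3\ge4a\lambda Lwn$. Let
$J=aw\log R^*$ be the number of the last attempt that uses $R^*$. By
Lemma~\ref{lem:decomp}, the number $Y$ of landmarks in an attempt with parameter
$R^*$ satisfies
\[
\mathbb E[\,Y\cdot\mathbf 1_{\mathrm{light}}]\le
\frac{aw}{R^*}\cdot\frac{2\lambda Ln}{R^*}\le\frac{R^*}{2}.
\]
By Markov's inequality, such an attempt is light with $Y>R^*$ with probability
at most $1/2$. There are $aw$ such attempts, and they are independent.

Let $\mathcal E$ be the event that attempts $1,\dots,J$ are all light and well
marked, and that some attempt $j\le J$ has at most $R_j$ landmarks. By
Lemma~\ref{lem:decomp} and \eqref{eq:mark},
\[
\Pr[\text{not }\mathcal E]\le
J\bigl(2Ln^2e^{-aw/2}+n^3e^{-aw}\bigr)+2^{-aw}.
\]
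Here $n\le2^w$ and $J=O(aw(w+\log a))$, so the right side is at most
$n^{-\gamma}$ when $a$ is large enough. The event $\mathcal E$ does not depend
on the adversary. Assume from now on that it holds, and let $j^*\le J$ be the
first attempt with at most $R_{j^*}$ landmarks.

\paragraph{Correctness.}
No node overflows in attempt $j^*$, so no later attempt is ever started. By
Lemma~\ref{lem:safe}, every result that is issued is the least identifier.

Suppose that no node ever decides, and let $j\le j^*$ be the last attempt that
is started. Starting an attempt sends messages on all out-arcs, so every node
joins attempt $j$, and none leaves it. By Lemma~\ref{lem:live}, all nodes send
their last pulse. All landmarks therefore close, and every node learns all the
announcements and decides. This is a contradiction. So some node decides, and
the result reaches everyone.

\paragraph{Cost.}
In attempt $j$ a node forwards at most $R_j$ announcements of type $\msg{open}$.
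It never learns $\msg{close}(x)$ before $\msg{open}(x)$, so announcements cost
at most $2R_jm$ messages. Adding the bounds of Lemmas~\ref{lem:build}
and~\ref{lem:live}, the attempt costs $O((\lambda5^L+\lambda^2L)R_jm)$. We have
$\sum_{j\le J}R_j\le2awR^*$ and $R^*=n^{1/3}2^{O(\sqrt{\log n})}$. The total,
including $m$ result messages, is $m\,n^{1/3}2^{O(\sqrt{\log n})}$. All tags and
counters in these attempts fit in $O(w)$ bits. \qed

\subsection{Consequences}

\begin{corollary}
With the cost and success probability of Theorem~\ref{thm:rand}, the nodes can
compute the minimum of $O(\log n)$-bit inputs and halt. Likewise, a source can
broadcast an $O(\log n)$-bit value and learn that every node has received it.
\end{corollary}

\begin{proof}
For the minimum, initialize $\mu$ to the input. For the broadcast, let only the
source wake up spontaneously, and attach the value to every message. By
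Lemma~\ref{lem:safe}, all nodes have woken up before any result is issued.
\end{proof}

\begin{corollary}
There is an election algorithm that never gives a wrong output, halts with
probability $1$, and sends $m\,n^{1/2+o(1)}$ bits with high probability.
\end{corollary}

\begin{proof}
Set $q=1$, and let a node also overflow when it finds itself in more than
$\lambda$ balls of one level. Every attempt is now well marked.
Lemmas~\ref{lem:reach} and~\ref{lem:safe} do not assume a light run, so every
decision is correct.

No node overflows in a light attempt with at most $R$ breakpoints. If such an
attempt exists, there is thus a last attempt that is started. If nobody decided,
all nodes would stay in that attempt. It would be light, since otherwise some
node would overflow, and the argument above would force a decision.

By Lemma~\ref{lem:decomp} and Markov's inequality, each attempt with
$R^2\ge4\lambda Ln$ is light and has at most $R$ breakpoints with probability at
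least $1/3$. So the algorithm halts with probability $1$. The cost calculation
is the one above, with $R^*$ the least power of two satisfying this inequality.
\end{proof}

\section{Deterministic Election and Spanning Trees}\label{sec:det}

A \defn{spanning in-tree} has a directed path from every node to its root. A
\defn{spanning out-tree} has a directed path from its root to every node. To
\defn{build} a tree, every node must output the set of its out-ports whose arcs
belong to the tree. This is what a node needs in order to send along the tree.

\begin{theorem}\label{thm:det}
A deterministic algorithm elects a leader, and builds a spanning in-tree and
out-tree rooted at the leader, with $O(n^2\log^2n)$ messages of $O(\log n)$
bits. Every node also learns $n$.
\end{theorem}

The \defn{name} of an arc is the $2w$-bit string formed by its tail's identifier
and its out-port number. On waking, a node sends on each out-arc the name of
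that arc. It handles no other message until it has received a name on every
in-arc. This takes $m<n^2$ messages, and every node completes it.

\subsection{One Explorer}

An \defn{explorer} is a token that walks along arcs. It keeps an append-only
\defn{log} of the distinct vertices it has visited and the distinct arcs it has
crossed, with their ports. Let $H$ be the graph in the log, and let $z$ be the
explorer's position. Since $H$ is the trace of a walk, every vertex of $H$
reaches $z$ in $H$. So the set $C$ of vertices reachable from $z$ in $H$ is a
strong component of $H$, and no arc of $H$ leaves it.

In one \defn{move}, the explorer looks for an arc of $G$ that leaves $C$. If
there is none, then $C=V$ by strong connectivity, and the explorer
\defn{finishes}. Otherwise it follows a shortest path in $H$ to the tail of such
an arc and crosses it. Trying the arcs one at a time would be too expensive, so
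the arc is found by counting.

\begin{lemma}\label{lem:explore}
While an explorer has visited at most $k$ vertices, it begins at most $2k-1$
moves. These moves can be implemented with $O(k^2w)$ messages in total.
\end{lemma}

\begin{proof}
A move to a new vertex increases the number of strong components of $H$ by one.
A move to an old vertex outside $C$ decreases it, because that vertex reaches
$C$ in $H$. The number starts at $1$ and stays positive. So at most $k-1$ moves
of each kind are completed, and at most one more is begun. The log thus has
$O(k)$ entries.

All messages sent for the explorer use arcs that it has crossed or is crossing.
Before sending such a message on an arc, a node sends the log entries that it
has not yet sent on that arc. Each entry passes over each arc at most once, at a
total cost of $O(k^2)$. In effect, every message carries the current log.

For a bit string $\pi$, let $f(\pi)$ be the number of arcs leaving $C$ whose
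names begin with $\pi$. Then $f(\pi)=\sum_{v\in C}(o_v-i_v)$. Here $o_v$ counts
the out-arcs of $v$ whose names begin with $\pi$, and $i_v$ counts the in-arcs
of $v$ whose names begin with $\pi$ and whose tails lie in $C$. A node can
compute both numbers from the log, $z$ and $\pi$.

To evaluate $f(\pi)$, the node $z$ sends the query down a breadth-first out-tree
of $H[C]$. The terms are added along a breadth-first in-tree of $H[C]$. Both
trees are rooted at $z$, with ties broken by identifiers, so all nodes of $C$
derive the same trees from the log. An evaluation costs $O(k)$ messages.

The empty string tests whether a leaving arc exists. If one does, $2w$ further
evaluations find the name of such an arc, one bit at a time. Walking to it costs
$O(k)$. A move therefore costs $O(kw)$, apart from the log.
\end{proof}

\subsection{Many Explorers and Proof of Theorem~\ref{thm:det}}

Each explorer has a \defn{level} and a \defn{label}. Explorers of one level have
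distinct labels and are compared by them. Explorers of different levels ignore
each other. Every node creates a level-$0$ explorer labeled with its identifier.
The rules within a level are as follows.
\begin{enumerate}
\item An explorer \defn{claims} each unclaimed vertex that it enters, including
the vertex where it is created. At a vertex claimed by another explorer, it
\defn{stops} for good, and that other explorer is its \defn{target}.
\item If $A$ stops with target $B$ and $A<B$, the vertex where $A$ stops raises
$B$'s \defn{flag}. A vertex claimed by $B$ that raises or receives this flag
sends it once on each of its out-arcs that $B$ has crossed. It also sends it,
behind $B$, on any out-arc that $B$ first crosses later.
\item If $B$ stops with a target smaller than $B$, and $B$'s flag arrives at the
vertex where it stopped, then $B$ is \defn{promoted}: that vertex creates an
explorer of the next level with $B$'s label.
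\end{enumerate}
If $B$ stops and its flag is raised anywhere, the flag does reach the stopping
vertex, because it can follow the rest of $B$'s walk.

Every promoted $B$ is the target of some $A<B$. This $A$ is not promoted, and it
has only one target. So at most half of the explorers of a level are promoted,
and at most $1+\log n$ levels are nonempty.

By Lemma~\ref{lem:explore}, every explorer eventually stops or finishes. Suppose
that none finishes, and consider the last nonempty level. Each of its explorers
has a target other than itself, so following targets leads to a cycle. The
largest explorer on the cycle has a smaller target and is the target of a
smaller explorer. It is therefore promoted, a contradiction.

So some explorer finishes. Its log contains all identifiers, and it floods the
least one as the leader. If several finish, they flood the same value. Within a
level the sets of claimed vertices are disjoint, so the squares of their sizes
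sum to at most $n^2$. A level thus costs $O(n^2w)$ messages, flags included.
The total is $O(n^2\log^2n)$.

To build the trees, the leader launches one more explorer, which ignores all
claims. When it finishes, $H$ is strongly connected and spans $V$. The final log
is sent to all nodes along an out-tree of $H$. Each node computes from it the
number $n$ and the two breadth-first trees of $H$ rooted at the leader. It
passes the log on, outputs its ports, and halts. This adds $O(n^2w)$ messages.
\qed

\section{Spanning Trees Need $\Omega(n^2)$ Bits}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Suppose that a randomized algorithm builds a spanning in-tree, with any root,
with probability at least $2/3$ on every directed network. For all sufficiently
large $n$ and all $n\le m\le n^2$, there is a network with $n$ nodes and
$\Theta(m)$ arcs on which it sends $\Omega(n^2)$ bits in expectation. The same
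holds for spanning out-trees.
\end{theorem}

The proof uses the combination-lock graph, a standard hard instance for
traversing digraphs.

\begin{proof}
Let $\ell=\lfloor n/3\rfloor$. A \defn{lock} has nodes $v_1,\dots,v_\ell$,
forward arcs $(v_j,v_{j+1})$ for $1\le j<\ell$, and return arcs $(v_j,v_1)$ for
$2\le j<\ell$. Take two locks, and a strongly connected graph with $\Theta(m)$
arcs on the remaining nodes. Join the three parts in a directed ring by three
arcs, entering each lock at $v_1$ and leaving it at $v_\ell$.

In each lock and for each $2\le j<\ell$, choose the port $X_j\in\{1,2\}$ of the
forward arc of $v_j$ uniformly and independently. Fix the identifiers and all
other ports. Wake all nodes before any message is delivered, and deliver
messages in the order in which they are sent.

Consider a lock that does not contain the root of a correct tree. In an in-tree,
the path from $v_1$ to the root uses all forward arcs, so they are the parent
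arcs. In an out-tree, every forward arc is used because it is the only arc into
its head. No return arc is used, because $v_1$ is an ancestor of the whole lock.
In both cases each $v_j$ with $2\le j<\ell$ outputs exactly $\{X_j\}$. At least
one lock avoids the root. So we can fix one of the two locks for which this
event, call it $\mathcal F$, has probability at least $1/3$.

For $2\le i\le\ell$, let $M_i$ be the sequence of messages sent on
$(v_{i-1},v_i)$ in this lock, and let $|M_i|$ be its total number of bits. This
arc is the only in-arc of $v_i$. Once the random bits are fixed, $M_i$ therefore
determines the output of $v_i$ and the messages it sends on each numbered port.
On $\mathcal F$, and for $i<\ell$, the output reveals $X_i$, and so $M_{i+1}$ is
determined as well. Repeating this, there is a function, depending only on $i$
and the random bits, that maps $M_i$ to $(X_i,\dots,X_{\ell-1})$ whenever
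$\mathcal F$ holds.

Let $i\le\ell/2$. The vector $(X_i,\dots,X_{\ell-1})$ is uniform on at least
$2^{\ell/2}$ values and independent of the random bits. There are at most $4^b$
sequences of nonempty bit strings with total length at most $b$. Hence
\[
\Pr\bigl[\mathcal F\text{ and }|M_i|\le\ell/8\bigr]
\le4^{\ell/8}\,2^{-\ell/2}=2^{-\ell/4}.
\]
It follows that $\mathbb E|M_i|\ge(1/3-2^{-\ell/4})\,\ell/8$. Summing over
$2\le i\le\ell/2$ gives $\Omega(n^2)$ bits in expectation. Some fixed choice of
the ports attains at least this average.
\end{proof}

\section{Conclusions}

Election in directed networks takes at most
$\min\{m\,n^{1/3+o(1)},\,\Ot(n^2)\}$ bits, while a spanning tree takes
$\tilde\Theta(n^2)$. With two-way links, a single algorithm solves both problems
with nearly optimal communication. With one-way links, their costs differ by a
polynomial factor whenever $m\le n^{5/3-\epsilon}$ for a constant $\epsilon>0$.

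The main remaining question is whether $m^{1+o(1)}$ bits suffice for election.
The expensive part of the present algorithm is the backward search, which spends
about $R$ messages per arc at radius $R$. A search costing $R^{\theta}$ per arc,
for some $\theta<1$, would allow a better balance among the decomposition, the
sweeps and the landmarks.

Randomization also deserves a closer look. Can a deterministic algorithm elect a
leader on sparse networks with $n^{2-\Omega(1)}$ bits? By
Theorem~\ref{thm:lower}, it would have to do so without building a spanning
tree. Finally, can the bounds proved here be achieved with $O(\log n)$ bits of
memory per link?

\end{document}
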